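\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\euler}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Flat ground state bands for perturbed Landau Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a uniformly discrete planar set whose upper density is less than half
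the density of a Landau level. We construct a small real analytic electric potential
for which the spectrum of the perturbed Landau Hamiltonian begins with an isolated
eigenvalue, carrying one Gaussian eigenfunction for each point of $Z$.
This yields periodic potentials with an exactly flat lowest band at every flux larger
than two, and mixing random potentials with a discontinuous integrated density of states.
The difficulty is to cancel the tunnelling between all pairs of points at once.
\end{abstract}

\maketitle

\section{Introduction}

The broadening of Landau levels by an electric potential is basic to the theory of the
quantum Hall effect. For random potentials it is expressed by continuity of the
integrated density of states (IDS), which is a hypothesis in results on the Hall
conductance of general ergodic Landau Hamiltonians \cite{GKS}. For periodic potentials
and rational flux it is expressed by absolute continuity of the spectrum, that is, by
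the absence of flat bands \cite{Klopp}. Without a magnetic field both properties hold
for all bounded potentials of the respective type in the plane \cite{BK,Thomas}.
With a field they fail for constant potentials. To the best of our knowledge it has
remained open whether every non-constant bounded periodic or ergodic potential
completely removes the infinite degeneracy of the lowest Landau level.

Our main result, Theorem~\ref{thm:main}, gives a negative answer. It concerns
\begin{equation*}
 H_B+V,\quad\text{where}\quad H_B=(-i\nabla-A)^2,\quad A=(B/2)(-x_2,x_1),\quad B>0 .
\end{equation*}
For any uniformly discrete $Z\subset\RR^2$ of upper density below $B/(4\pi)$ we find a
small real analytic $V$ such that $\inf\sigma(H_B+V)$ is an isolated eigenvalue with a
basis of eigenfunctions centred at the points of $Z$. Lattices give flat lowest bands
for every flux larger than two, rational or not (Corollary~\ref{cor:per}). Point
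processes give ergodic, and even mixing, potentials whose IDS jumps at the bottom of the
spectrum (Corollary~\ref{cor:IDS}).

The starting point is an idea which T\"aufer and Veseli\'c \cite{TV}, building on
\cite{CHK03}, used to prove a Wegner estimate. One first shows that a suitable function
$W$ is positive on an unperturbed Landau level. The eigenvalue equation then controls
the components outside this level, so that at weak coupling a non-linear perturbation
can be handled like a linear one. We use this scheme for the opposite purpose. In
Lemma~\ref{lem:ucp} we construct a sign-changing $W$ whose compression to the lowest
level annihilates the coherent states centred in $Z$ and is strictly positive on their
orthogonal complement. Theorem~\ref{thm:abstract}, a variant of \cite[Theorem~4.1]{TV},
carries this positivity over to potentials $\lambda W+O(\lambda^2)$.

The correction $O(\lambda^2)$ has to make the degeneracy exact, and here the usual
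reduction to one Landau level is not enough. For bounded $V$, the matrix element between
coherent states at distance $r$ is $O(\euler^{-Br^2/8})$. The direct estimates for
higher orders of perturbation theory decay more slowly, so one cannot hope to cancel
those terms one by one. We therefore write each eigenfunction as a Gaussian times
$\euler^{u}$ and apply the reduction to the equation for $u$. That equation is governed
by the Landau Hamiltonian with the \emph{doubled} field $2B$, and no decay is lost.

We turn to earlier work. Continuity of the IDS is known for alloy-type potentials with
continuous single-site distribution \cite{CHK03,CHK07} and for weak breather potentials
\cite{TV}; see \cite{PT,OT} for the sharpest uncertainty relations for $H_B$.
Periodic magnetic fields of zero flux give absolutely continuous spectrum \cite{BS}.
For a constant field with rational flux the same holds for generic periodic $V$
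\cite{Klopp}. The closest results are due to Danilov. If the flux is $1/Q$ with an integer $Q$
and $V$ has mean zero, only Landau levels can be eigenvalues \cite{D1}. For each
$n\geq1$ there are non-constant periodic $V$ of mean zero for which the excited level
$(2n+1)B$ remains an eigenvalue \cite{D2}. These examples concern neither the lowest
level nor eigenvalues away from the Landau levels. Infinitely degenerate ground states
are known for Pauli operators \cite{DN} and for point interactions \cite{PS}, which are
not of the above form with bounded non-constant $V$. Finally, Fefferman, Shapiro and
Weinstein \cite{FSW} constructed deep double wells in a constant field for which
tunnelling vanishes, and suggested this effect as a route to flat bands. We obtain exact
cancellation for infinitely many sites, although our potentials are weak and are not
sums of compactly supported wells.

Section~\ref{sec:results} contains the statements, Section~\ref{sec:ucp} the uncertainty
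principle, and Section~\ref{sec:proof} the abstract theorem and the construction of $V$.

\section{Notation and main result}\label{sec:results}

Let $\Lambda_R(x):=x+[-R/2,R/2)^2$ and $\Lambda_R:=\Lambda_R(0)$. A set $Z\subset\RR^2$
is \emph{uniformly discrete} if its separation
$\inf\{|\zeta-\zeta'|:\zeta,\zeta'\in Z,\ \zeta\neq\zeta'\}$ is positive. Its upper
density is
\[
 D^+(Z):=\limsup_{R\to\infty}\ \sup_{x\in\RR^2}\frac{\#(Z\cap\Lambda_R(x))}{R^2},
\]
and $D^-(Z)$ is defined in the same way with $\liminf$ and $\inf$. A family $(f_j)$ is a
\emph{Riesz basis} of its closed span if $\norm{\sum c_jf_j}^2$ is bounded above and
below by positive multiples of $\sum|c_j|^2$. Scalar products are antilinear in the
first argument. Recall that a Landau level has $B/(2\pi)$ states per unit area.

\begin{theorem}[Flat ground state band]\label{thm:main}
Let $B>0$ and let $Z\subset\RR^2$ be non-empty and uniformly discrete with
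$D^+(Z)<B/(4\pi)$. There are $\lambda_0,C>0$ and, for each $0<\lambda<\lambda_0$, a
non-constant real analytic $V=V_{Z,\lambda}\colon\RR^2\to\RR$ with
$\norm{V}_\infty\leq C\lambda$ such that:
\begin{enumerate}[(i)]
\item $\sigma(H_B+V)\subset\{B\}\cup[B+\lambda/C,\infty)$.
\item The space $\ker(H_B+V-B)$ has a Riesz basis $(\Psi_\zeta)_{\zeta\in Z}$ with
\[
 |\Psi_\zeta(x)|\leq\exp\bigl(-B|x-\zeta|^2/4+C\lambda|x-\zeta|\bigr).
\]
\item All translates of $Z$ have the same $\lambda_0$ and $C$, and
$V_{Z+y,\lambda}=V_{Z,\lambda}(\cdot-y)$.
\end{enumerate}
\end{theorem}

A lattice $\Gamma$ with cell area $|\Gamma|$ has $D^+(\Gamma)=1/|\Gamma|$, and by (iii)
the potential inherits its periods. This gives the first consequence.

\begin{corollary}\label{cor:per}
Let $\Gamma$ be a lattice with flux $B|\Gamma|/(2\pi)>2$. There are arbitrarily small,
non-constant, real analytic, $\Gamma$-periodic potentials $V$ for which
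$\inf\sigma(H_B+V)$ is an isolated eigenvalue of infinite multiplicity, with one state
per cell.
\end{corollary}

For a bounded, $\RR^2$-stationary, ergodic potential $V_\omega$ the IDS is
\[
 N(E)=\EE\bigl[\operatorname{Tr}\bigl(\chi_{\Lambda_1}\chi_{(-\infty,E]}(H_B+V_\omega)
 \chi_{\Lambda_1}\bigr)\bigr],
\]
see \cite{HLMW} for its relation to eigenvalue counting on large squares.

\begin{corollary}\label{cor:IDS}
Let $Z_\omega$ be a stationary ergodic point process of intensity $\rho>0$ which almost
surely satisfies the assumptions of Theorem~\ref{thm:main}. For all small $\lambda>0$,
$V_\omega:=V_{Z_\omega,\lambda}$ is a bounded, stationary, ergodic potential, mixing if
$Z_\omega$ is mixing, and
\[
 N(E)=0\quad\text{for }E<B,\qquad N(E)=\rho\quad\text{for }B\leq E<B+\lambda/C .
\]
\end{corollary}

\begin{remark}
The potentials in Corollary~\ref{cor:per} have positive mean. Indeed, by (i) the
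expectation of $V$ is non-negative in every coherent state of the lowest level, and the
mean of $V$ is the average of these expectations. If they all vanished, the coherent
states would be ground states of $H_B+V$, forcing $V=0$. Thus, after subtracting the
mean, the eigenvalue lies strictly below $B$. The theorem of \cite{D1} quoted above
therefore extends to no flux larger than two.

Corollary~\ref{cor:IDS} covers the following processes.
\begin{itemize}
\item A lattice with a uniformly distributed shift. Every jump height in $(0,B/(4\pi))$
occurs in this way.
\item A Poisson process from which all points with a neighbour within distance
$R>4/\sqrt B$ are deleted. This process is mixing, and $D^+\leq4/(\pi R^2)<B/(4\pi)$.
\end{itemize}
\end{remark}

\section{Uncertainty principle}\label{sec:ucp}

By the dilation $x\mapsto\sqrt{B/2}\,x$ we may assume $B=2$. We identify $\RR^2$ with
$\CC$, write $\partial,\bar\partial$ for the Wirtinger derivatives, and integrate with
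respect to area. The operator $H:=(H_2-2)/4$ has spectrum $\{0,1,2,\dots\}$, and
\begin{equation}\label{eq:H}
 H\bigl(\euler^{-|z|^2/2}f\bigr)=\euler^{-|z|^2/2}\,D\bar\partial f,
 \qquad D:=\bar z-\partial .
\end{equation}
For $a\in\CC$ let
\[
 e_a(z):=\euler^{\bar az-a\bar z},\qquad
 \varphi_a(z):=e_a(z)\euler^{-|z-2a|^2/2},\qquad
 k_a(z):=e_a(z)\euler^{-|z-a|^2}.
\]
The function $e_a(z)=e_{-z}(a)$ is a unitary character in each variable, and $H$ commutes
with the magnetic translations $f\mapsto e_af(\cdot-2a)$. The coherent states
$\varphi_a$ span a dense subspace of $\ker H$. We denote the projection onto $\ker H$ by
$\Pi$ and note that
\begin{equation}\label{eq:product}
 \overline{\varphi_a(z)}\varphi_b(z)=\euler^{-|a-b|^2}e_{b-a}(z)\euler^{-|z-a-b|^2}.
\end{equation}
The $k_a$ are the coherent states of the lowest level for the doubled field,
$\cF:=\{F\euler^{-|z|^2}\in L^2:F\text{ entire}\}$. On $\cF$ we have
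\begin{equation}\label{eq:repr}
 \langle k_a,f\rangle=\frac\pi2f(a),\qquad
 \frac4{\pi^2}\int|k_a\rangle\langle k_a|\dd a=\operatorname{Id}.
\end{equation}

We quote the density theorem of Seip and Wallst\'en \cite{SW}. Let $\cF_\alpha$ be the
space of entire functions with $\norm F_\alpha^2:=\int|F|^2\euler^{-\alpha|z|^2}<\infty$.

\begin{lemma}\label{lem:SW}
Let $\alpha>0$ and let $L\subset\CC$ be uniformly discrete. If $D^+(L)<\alpha/\pi$, there
is $M$ such that for every $c\in\ell^2(L)$ some $F\in\cF_\alpha$ satisfies
$F(j)\euler^{-\alpha|j|^2/2}=c_j$ for all $j\in L$ and $\norm F_\alpha\leq M\norm c$.
If $D^-(L)>\alpha/\pi$, no non-zero $F\in\cF_\alpha$ vanishes on $L$.
\end{lemma}

From now on $L:=Z/2$, so that $D^+(L)=4D^+(Z)<2/\pi$. We fix $\alpha:=1+\pi D^+(L)/2$,
which lies in $(\pi D^+(L),2)$, and let $M$ be the best constant in Lemma~\ref{lem:SW}.
Constants $C$ may change from line to line. They depend only on $\alpha$, $M$ and the
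separation of $L$. These three numbers are unchanged when $L$ is translated, because
$F\mapsto F(\cdot+a)\euler^{-\alpha\bar az-\alpha|a|^2/2}$ is unitary on $\cF_\alpha$.

The weight $m(b):=\euler^{|b|}(1+|b|)^3$ satisfies $m(a+b)\leq m(a)m(b)$ and
\begin{equation}\label{eq:m}
 \int\frac{\dd c}{m(a-c)m(c-b)}+\sum_{j\in L}\frac1{m(a-j)m(j-b)}\leq\frac C{m(a-b)} .
\end{equation}

\begin{definition}
For bounded continuous $h\colon\CC\to\CC$ and bounded operators $X$ on $\cF$ put
\begin{gather*}
 h_b(x):=\int h(y)e_{-b}(y)\euler^{-|x-y|^2}\dd y,\\
 \norm h_*:=\sup_{b,x}m(b)|h_b(x)|,\qquad
 \norm X_*:=\sup_{a,b}m(a-b)|\langle k_a,Xk_b\rangle| .
\end{gather*}
Let $\cM$ and $\cJ$ be the spaces of those $h$ and $X$, respectively, with finite norm.
A family $(f_j)_{j\in L}$ in $\cF$ is \emph{$K$-localized} if $|f_j(z)|\leq K/m(z-j)$
for all $j$ and $z$.
\end{definition}

The following facts are immediate from \eqref{eq:repr}, \eqref{eq:m} and Schur's test.
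We have $\norm X\leq C\norm X_*$ and $\norm{XX'}_*\leq C\norm X_*\norm{X'}_*$. If
$(f_j)$ is $K$-localized and $(f'_j)$ is $K'$-localized, then
\begin{equation}\label{eq:loc}
 \sum_j|\langle f_j,f\rangle|^2\leq CK^2\norm f^2\quad(f\in\cF),\qquad
 \Bigl\lVert\sum_j|f_j\rangle\langle f_j'|\Bigr\rVert_*\leq CKK' .
\end{equation}

The next two lemmas are versions of known facts about modulation spaces and the Weyl
calculus, cf.~\cite{Gr}. If a function $f$ of two real variables extends holomorphically
to the tube $\{\xi\in\CC^2:|\operatorname{Im}\xi|<r\}$, we write $|f|_r$ for its supremum
norm there.

\begin{lemma}\label{lem:M}
\begin{enumerate}[(a)]
\item If $h\in\cM$, then $h=\pi^{-2}\int e_bh_b\dd b$ and $|h_b|_3\leq C\norm h_*/m(b)$.
\item If $h=\int e_bf^b\dd b$ for a measurable family with $|f^b|_1\leq K/m(b)$, then
$\norm h_*\leq CK$.
\item $\cM$ is a Banach space with translation invariant norm. We have
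$|h|_{1/2}\leq C\norm h_*$ and $\norm{hh'}_*\leq C\norm h_*\norm{h'}_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The formula is Fourier inversion for $y\mapsto h(y)\euler^{-|x-y|^2}$ at $y=x$.
The function $h_b$ is entire on $\CC^2$. Expanding the square in the exponent gives
$|h_b(\xi)|=\euler^{|\operatorname{Im}\xi|^2}|h_{b'}(\operatorname{Re}\xi)|$ for some
$b'$ with $|b-b'|=|\operatorname{Im}\xi|$.

(b) A shift of the contour gives
$|(e_bf^b)_a(x)|\leq C\euler^{-2|a-b|}|f^b|_1\leq C|f^b|_1/m(a-b)$. Integrate in $b$ and
use \eqref{eq:m}.

(c) Since $|e_b|_{1/2}=\euler^{|b|}$, part (a) gives the first inequality. Hence Cauchy
sequences converge uniformly, which implies completeness. Translation invariance is
clear. For products apply (b) and \eqref{eq:m} to
$f^b=\pi^{-4}\int h_ah'_{b-a}\dd a$.
\end{proof}

\begin{lemma}\label{lem:Op}
The formula
\begin{equation}\label{eq:Op}
 \langle k_a,\Op(h)k_b\rangle=\frac{\langle\varphi_a,h\varphi_b\rangle}{2k_b(a)}
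 =\frac12e_a(b)\,h_{a-b}(a+b)
\end{equation}
defines a linear bijection $\Op\colon\cM\to\cJ$ with $\norm{\Op(h)}_*=\norm h_*/2$ and
$\Op(\bar h)=\Op(h)^*$.
\end{lemma}

\begin{proof}
The two expressions agree by \eqref{eq:product}; call them $K(a,b)$. The first shows that
$K(a,b)\euler^{|a|^2+|b|^2}$ is entire in $(a,\bar b)$, and the second that
$|K(a,b)|\leq\norm h_*/(2m(a-b))$. By Schur's test, the kernel $4K/\pi^2$ defines a
bounded operator on $\cF$, and by \eqref{eq:repr} its matrix elements are $K(a,b)$. The
statements on norms and adjoints can be read off from \eqref{eq:Op}.

For surjectivity put
\[
 s_{a,b}(z):=\pi\varphi_a(z)\overline{\varphi_b(z)}/k_a(b)
 =\pi e_b(a)e_{a-b}(z)\euler^{-|z-a-b|^2}.
\]
The Gaussian integral
$\int\overline{\varphi_{a'}}\varphi_a\overline{\varphi_b}\varphi_{b'}
=\frac\pi2k_a(a')k_{b'}(a')k_a(b)k_{b'}(b)$
shows that $\Op(s_{a,b})=|k_a\rangle\langle k_b|$. Given $X\in\cJ$, let
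$h:=(2/\pi)^4\iint\langle k_a,Xk_b\rangle s_{a,b}\dd a\dd b$. Integrating first over
$a+b$ with $a-b$ fixed, we see that Lemma~\ref{lem:M}(b) applies. So $h\in\cM$, and
$\Op(h)=X$ by \eqref{eq:repr}.
\end{proof}

For $j\in L$ let $F_j\in\cF_\alpha$ be the function of least norm with $F_j(0)=2/\pi$
and $F_j(l-j)=0$ for $l\in L\setminus\{j\}$. By Lemma~\ref{lem:SW} we have
$\norm{F_j}_\alpha\leq M$, hence $|F_j(z)|\leq C\euler^{\alpha|z|^2/2}$. As $\alpha<2$,
the families
\[
 \theta_j(z):=F_j(z-j)k_j(z),\qquad\theta'_j(z):=(z-j)\theta_j(z)
\]
are $C$-localized. By \eqref{eq:repr}, $\langle\theta_j,k_l\rangle=\delta_{jl}$ and
$\langle\theta'_j,k_l\rangle=0$ for $j,l\in L$. Define
\[
 p:=\sum_{j\in L}|k_j\rangle\langle\theta_j|,\qquad q:=\operatorname{Id}-p,\qquad
 W:=\Op^{-1}(q^*q).
\]
Then $p$ and $q$ are idempotents in $\cJ$, $qk_j=0$ for $j\in L$, and $W$ is real.
Since $\theta_j'\perp\Ran p$, we have $q\neq0$ and so $\norm q\geq1$. Therefore
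$1/C\leq\norm W_*\leq C$.

\begin{lemma}\label{lem:ucp}
The family $(\varphi_j)_{j\in L}$ is a Riesz basis of its closed span, with bounds $1/C$
and $C$. If $\Pi_Z$ is the orthogonal projection onto this span, then
\[
 \Pi W\Pi\geq C^{-1}(\Pi-\Pi_Z).
\]
\end{lemma}

\begin{remark}
The isometry $J$ in the proof is the balanced beam splitter of quantum optics, and
\eqref{eq:J} is the known relation between Husimi and Wigner functions, cf.~\cite{LP}.
\end{remark}

\begin{proof}
Since $\langle\varphi_a,\varphi_b\rangle=\pi k_b(a)^2$, the rule
$J\varphi_a:=\frac2{\sqrt\pi}k_a\otimes k_a$ defines an isometry
$J\colon\Ran\Pi\to\cF\otimes\cF$. By \eqref{eq:repr} and \eqref{eq:Op},
\begin{equation}\label{eq:J}
 \langle f,hf\rangle=\langle Jf,(\Op(h)\otimes1)Jf\rangle
 \qquad(f\in\Ran\Pi,\ h\in\cM).
\end{equation}
Tensoring the first bound in \eqref{eq:loc} with the identity and taking adjoints, we
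get for every $C$-localized family
\begin{equation}\label{eq:bessel}
 \sum_j\norm{(\langle f_j|\otimes1)\Phi}^2\leq C\norm\Phi^2,\qquad
 \Bigl\lVert\sum_jf_j\otimes r_j\Bigr\rVert^2\leq C\sum_j\norm{r_j}^2 .
\end{equation}
Together with $(\langle\theta_j|\otimes1)J\varphi_l=\frac2{\sqrt\pi}\delta_{jl}k_j$ this
proves the Riesz bounds.

Let $f$ be a finite linear combination of the $\varphi_a$, $a\in\CC$. Put $\Phi:=Jf$ and
$g_j:=(\langle\theta_j|\otimes1)\Phi$. Then
\[
 \epsilon^2:=\langle f,Wf\rangle=\norm{(q\otimes1)\Phi}^2,\qquad
 (p\otimes1)\Phi=\sum_jk_j\otimes g_j .
\]
Let $\mathfrak a(F\euler^{-|z|^2}):=\frac12F'\euler^{-|z|^2}$, so that
$\mathfrak ak_a=\bar ak_a$. By \eqref{eq:repr},
$\langle\theta_j',k_a\rangle=(\bar a-\bar j)\langle\theta_j,k_a\rangle$. As $\Phi$ is a
combination of vectors $k_a\otimes k_a$ and $\theta'_j\perp\Ran p$, it follows that
\[
 (\mathfrak a-\bar j)g_j=(\langle\theta_j'|\otimes1)\Phi
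 =(\langle\theta_j'|\otimes1)(q\otimes1)\Phi .
\]
Hence $\sum_j\norm{(\mathfrak a-\bar j)g_j}^2\leq C\epsilon^2$ by \eqref{eq:bessel}.

The functions $(z-j)^nk_j$, $n\geq0$, form an orthogonal basis of $\cF$ with squared
norms $\frac\pi2n!2^{-n}$, and $\mathfrak a-\bar j$ maps the $n$-th of them to $n/2$
times the preceding one. Thus
$\norm{(\mathfrak a-\bar j)g_j}^2\geq\frac12\dist(g_j,\CC k_j)^2$. We can therefore
write $g_j=c_jk_j+r_j$ with $c\in\ell^2(L)$ and $\sum_j\norm{r_j}^2\leq C\epsilon^2$.
By \eqref{eq:bessel}, the vector
\[
 \Phi-\sum_jc_jk_j\otimes k_j=(q\otimes1)\Phi+\sum_jk_j\otimes r_j
\]
has norm at most $C\epsilon$. Since $J$ is isometric,
$\norm{(\Pi-\Pi_Z)f}\leq C\epsilon$. The claim follows by density.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The first ingredient is abstract. It adapts \cite[Theorem~4.1]{TV} to an uncertainty
relation which has a kernel.

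\begin{theorem}\label{thm:abstract}
Let $H$ be self-adjoint with $\sigma(H)\subset\{0\}\cup[1,\infty)$ and let $\Pi$ be the
projection onto its kernel. Let $W,w$ be bounded and symmetric, and let $\Pi_0\leq\Pi$
and $\Pi_1$ be orthogonal projections. Assume that, for some $C_1,C_2,\lambda>0$,
\begin{gather*}
 \Pi W\Pi\geq C_1(\Pi-\Pi_0),\qquad\norm W\leq C_2,\qquad
 \norm{w-\lambda W}\leq C_2\lambda^2,\\
 \Ran\Pi_1\subset\ker(H+w),\qquad\norm{(1-\Pi_1)\Pi_0}\leq1/2 .
\end{gather*}
If $\lambda$ is small enough, depending only on $C_1$ and $C_2$, then
\[
 H+w\geq\frac{C_1\lambda}2(1-\Pi_1).
\]
\end{theorem}

\begin{proof}
In this proof $C$ depends only on $C_1,C_2$, and $\lambda\leq1$. The space $\Ran\Pi_1$
reduces $H+w$. If the claim fails, there is a unit vector $f\perp\Ran\Pi_1$ in the
spectral subspace of $H+w$ for $[-\norm w,C_1\lambda/2)$. Then $\norm{\Pi_0f}\leq1/2$ and
\[
 \norm{(1-\Pi)f}\leq\norm{Hf}\leq\norm{(H+w)f}+\norm w\leq C\lambda .
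\]
Using $H\geq0$ we obtain
\[
 \frac{C_1\lambda}2>\langle f,(H+w)f\rangle
 \geq\lambda\langle\Pi f,W\Pi f\rangle-C\lambda^2
 \geq\frac{3C_1\lambda}4-C\lambda^2,
\]
which is impossible for small $\lambda$.
\end{proof}

We return to $H=(H_2-2)/4$ and invert the operator $D$ from \eqref{eq:H} away from $\cF$.
For bounded $h$ define
\begin{align*}
 Ph(z)&:=\frac2\pi\int h(y)k_y(z)\dd y
   =\frac2\pi\int h(z-t)e_{-t}(z)\euler^{-|t|^2}\dd t,\\
 Gh(z)&:=-\frac1\pi\int\frac{h(y)k_y(z)}{\bar z-\bar y}\dd y
   =-\frac1\pi\int h(z-t)e_{-t}(z)\frac{\euler^{-|t|^2}}{\bar t}\dd t .
\end{align*}
From $Dk_y=2(\bar z-\bar y)k_y$ and $\partial(1/\bar z)=\pi\delta_0$ we get
\begin{equation}\label{eq:DG}
 DGh=h-Ph .
\end{equation}
Moreover, $|P[h(\cdot+2j)](z)|=\frac2\pi|h_z(z+2j)|$. Taking $a=z+j$ and $b=j$ in
\eqref{eq:Op}, we see that for $h\in\cM$
\begin{equation}\label{eq:constraint}
 \Op(h)k_j=0\quad\Longleftrightarrow\quad P[h(\cdot+2j)]=0 .
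\end{equation}
Let $S$ be the Beurling transform, the Fourier multiplier with $\bar\partial S=\partial$.
It is bounded on $L^4(\RR^2)$ by \cite{CZ}.

\begin{lemma}\label{lem:G}
$G$ maps $\cM$ into $L^4$, and both $G$ and $SG$ are bounded on $\cM$.
\end{lemma}

\begin{proof}
Let $|f|_3\leq1$. Since $|e_{-t}|_3=\euler^{6|t|}$, the integrals over $t$ give
$|Gf|_3+|Pf|_3\leq C$. By Cauchy's estimate, $|\partial Gf|_2\leq C$. The identity
\eqref{eq:DG} continues to the tube as
\[
 (\xi_1-i\xi_2)\,Gf=f-Pf+\partial Gf .
\]
Hence $|Gf(\xi)|\leq C/(1+|\operatorname{Re}\xi|)$ for $|\operatorname{Im}\xi|<2$. By
Cauchy's estimate again, $\nabla Gf$ obeys the same bound for
$|\operatorname{Im}\xi|<1$.

For $b\in\CC$ we have $G(e_bf)=e_bg$, where $g:=(G[f(\cdot+b)])(\cdot-b)$. By the above,
$|g|_1\leq C$, and $\xi\mapsto g(\cdot+\xi)$ is a holomorphic map from
$\{|\operatorname{Im}\xi|<1\}$ to the Sobolev space $W^{1,4}(\RR^2)$, bounded by $C$.
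The operator $S_b:=e_{-b}Se_b$ commutes with translations and has the same $L^4$ norm as
$S$. So it is bounded on $W^{1,4}$, uniformly in $b$. Since $W^{1,4}$ embeds into the
bounded continuous functions, $\xi\mapsto(S_b[g(\cdot+\xi)])(0)$ is a bounded holomorphic
extension of $S_bg$. Thus $SG(e_bf)=e_bS_bg$ with $|S_bg|_1\leq C$.

Apply this to the functions $h_b$ in the decomposition of Lemma~\ref{lem:M}(a). The
resulting integrals for $Gh$ and $SGh$ converge absolutely in $L^4$, and
Lemma~\ref{lem:M}(b) bounds them in $\cM$.
\end{proof}

\begin{lemma}\label{lem:N}
There are $\epsilon_0>0$ and a map
$\mathcal N\colon\{w\in\cM:\norm w_*\leq\epsilon_0\}\to\cM$ with $\mathcal N(0)=0$ and
\begin{equation}\label{eq:lip}
 \norm{\mathcal N(w)-\mathcal N(w')}_*\leq C(\norm w_*+\norm{w'}_*)\norm{w-w'}_*
\end{equation}
with the following property. For each such $w$, real or not, there is a smooth $u$ with
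$u(0)=0$ and $\norm{\partial u}_*+\norm{\bar\partial u}_*\leq C\norm w_*$ such that
\[
 (H+w)(\varphi_0\euler^u)=\varphi_0\euler^u\cdot P[w-\mathcal N(w)] .
\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:M}(c) and~\ref{lem:G}, the bilinear map $(h,h')\mapsto Gh\cdot SGh'$
is bounded on $\cM$. For small $\epsilon_0$ the contraction principle gives a unique
solution of
\[
 h=-w+Gh\cdot SGh,\qquad\norm h_*\leq2\epsilon_0 .
\]
It vanishes for $w=0$ and is $2$-Lipschitz in $w$. Hence $\mathcal N(w):=Gh\cdot SGh$
satisfies \eqref{eq:lip}. Since $\bar\partial SGh=\partial Gh$, there is $u$ with
$u(0)=0$, $\bar\partial u=Gh$ and $\partial u=SGh$. By \eqref{eq:H} and \eqref{eq:DG},
\[
 \frac{H(\varphi_0\euler^u)}{\varphi_0\euler^u}
 =D\bar\partial u-\partial u\,\bar\partial u
 =h-Ph-\mathcal N(w)=-w+P[w-\mathcal N(w)].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: a complex potential.}
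For $\norm w_*\leq\epsilon_0$ and $j\in L$ put
\[
 \mathcal N_j(w):=\mathcal N\bigl(w(\cdot+2j)\bigr)(\cdot-2j),\qquad
 X(w):=\sum_{j\in L}\Op(\mathcal N_j(w))\,|k_j\rangle\langle\theta_j| .
\]
If $h^j\in\cM$ for $j\in L$, then by \eqref{eq:repr} the family $(\Op(h^j)k_j)_j$ is
$C\sup_j\norm{h^j}_*$-localized. By \eqref{eq:loc}, $X$ therefore takes values in $\cJ$
and satisfies the bound \eqref{eq:lip}. Also $X(0)=0$. Consider the equation
\begin{equation}\label{eq:fix}
 \Op(w)=\lambda q^*q+X(w)+X(w)^*q .
\end{equation}
By Lemma~\ref{lem:Op}, for small $\lambda$ it is the fixed point equation of a
contraction of the ball $\norm w_*\leq\lambda(\norm W_*+1)$. Its unique solution in this
ball satisfies
\begin{equation}\label{eq:w}
 \norm{w-\lambda W}_*\leq C\lambda^2 .
\end{equation}
Since $qk_j=0$, we have $\Op(w)k_j=X(w)k_j=\Op(\mathcal N_j(w))k_j$ for all $j\in L$.
We now use \eqref{eq:constraint}, apply Lemma~\ref{lem:N} to $w(\cdot+2j)$, and perform a
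magnetic translation. This gives functions
\begin{equation}\label{eq:Psi}
 \Psi_j=\varphi_j\euler^{u_j}\quad\text{with}\quad(H+w)\Psi_j=0,\quad u_j(2j)=0 .
\end{equation}
By Lemma~\ref{lem:M}(c), the derivatives of $u_j$ of any order $n\geq1$ are bounded by
$C_n\lambda$, uniformly in $j$. In particular, the $\Psi_j$ are Schwartz functions.

\emph{Step 2: the potential is real.}
We treat $Y:=\operatorname{Im}w$ as a counterterm, in the spirit of \cite{Moser}, and
show that the symmetry of $H$ forces it to vanish. Write $X=X(w)$. From \eqref{eq:fix}
and $X=Xp$ we obtain
\[
 2i\Op(Y)=p^*X-X^*p=p^*(X-X^*)p .
\]
Hence $\Op(Y)=p^*\Op(Y)p$, that is,
\[
 \langle k_a,\Op(Y)k_b\rangle=\sum_{j,l\in L}\langle k_a,\theta_j\rangle
 \langle k_j,\Op(Y)k_l\rangle\langle\theta_l,k_b\rangle .
\]
As $\sum_j|\langle k_a,\theta_j\rangle|\leq C$, formula \eqref{eq:Op} yields
\begin{equation}\label{eq:mu}
 \mu:=\sup_{b,c\in\CC}|Y_b(c)|\leq C\sup_{j,l\in L}|Y_{j-l}(j+l)| .
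\end{equation}
Note that $\mu\leq\norm Y_*<\infty$.

Fix $j,l\in L$ and put $b:=j-l$, $c:=j+l$. By \eqref{eq:Psi},
\[
 0=\langle\Psi_j,(H+w)\Psi_l\rangle-\langle(H+w)\Psi_j,\Psi_l\rangle
 =2i\langle\Psi_j,Y\Psi_l\rangle .
\]
Let $v:=\overline{u_j}+u_l-\overline{u_j(c)}-u_l(c)$ and
$g(y):=\euler^{-|y-c|^2}(\euler^{v(y)}-1)$. By \eqref{eq:product}, the last identity says
that $\int Y(y)e_{-b}(y)\euler^{-|y-c|^2}\euler^{v(y)}\dd y=0$. Parseval's formula then
gives
\[
 Y_b(c)=-\int Ye_{-b}\,g=-\frac2{\pi^3}\iint Y_{b+a}(x)\,g_{-a}(x)\dd a\dd x .
\]
Since $v(c)=0$, the function $g$ and its derivatives up to order four are bounded by
$C\lambda\euler^{-|y-c|^2/2}$. Integration by parts shows that
$|g_a(x)|\leq C\lambda(1+|a|)^{-4}\euler^{-|x-c|}$. Thus $|Y_b(c)|\leq C\lambda\mu$, and
\eqref{eq:mu} gives $\mu\leq C\lambda\mu$. For small $\lambda$ we conclude that $\mu=0$,
so $Y=0$.

\emph{Step 3: the spectrum.}
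We have $|\Psi_j-\varphi_j|\leq C\lambda\euler^{-|z-2j|^2/4}$. By Schur's test,
\[
 \Bigl\lVert\sum_jc_j(\Psi_j-\varphi_j)\Bigr\rVert\leq C\lambda\norm c_{\ell^2}.
\]
By Lemma~\ref{lem:ucp}, for small $\lambda$ the $\Psi_j$ are therefore a Riesz basis of
their closed span, and the projection $\Pi_1$ onto it satisfies
$\norm{(1-\Pi_1)\Pi_Z}\leq C\lambda\leq1/2$. In view of Lemma~\ref{lem:ucp},
\eqref{eq:w} and Step~2, Theorem~\ref{thm:abstract} applies with $\Pi_0=\Pi_Z$. It gives
\[
 H+w\geq(\lambda/C)(1-\Pi_1),\qquad\text{hence}\qquad\ker(H+w)=\Ran\Pi_1 .
\]
Put $V:=4w$, so that $H_2+V=2+4(H+w)$, and label the eigenfunctions by $\zeta=2j$. This
proves (i) and (ii). By Lemma~\ref{lem:M}(c), $V$ is real analytic and
$\norm V_\infty\leq C\lambda$. By \eqref{eq:w} and $\norm W_*\geq1/C$ it is non-zero.
Since the spectrum starts at $B=2$, it is not constant.

\emph{Step 4: covariance.}
Replace $Z$ by $Z+2c$. The constants do not change, and $F_j$ depends only on $L-j$. The
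unitary $U_cf:=e_cf(\cdot-c)$ on $\cF$ maps $k_j$ and $\theta_j$ to $k_{j+c}$ and the new
$\theta_{j+c}$, both multiplied by the phase $e_c(j)$. Moreover, \eqref{eq:Op} gives
$U_c\Op(h)U_c^*=\Op(h(\cdot-2c))$. Conjugating \eqref{eq:fix} by $U_c$, we see that
$w(\cdot-2c)$ solves the new equation. Uniqueness gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:IDS}]
The separation, $\alpha$ and $M$ are translation invariant measurable functions of
$Z_\omega$; here $M^2$ is a multiple of the norm of the inverse Gram matrix of the
normalized reproducing kernels of $\cF_\alpha$ at the points of $L$. By ergodicity they
are almost surely constant, so $\lambda_0$ and $C$ can be chosen non-random. The $F_j$
are obtained from the inverse Gram matrix, and $w$ is a limit of iterations. Hence
$V_\omega$ is a measurable function of $Z_\omega$. By (iii) it inherits stationarity,
ergodicity and mixing.

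By (i) it remains to compute $N(B)$. Apply the inverse square root of their Gram matrix
to the $\Psi_\zeta$. This yields an orthonormal basis $(\tilde\Psi_\zeta)$ of the
eigenspace. By Step~4, a shift of $Z$ acts on the $\Psi_\zeta$ by a magnetic translation
and phases, so it shifts the probability densities $|\tilde\Psi_\zeta|^2$. Stationarity
gives
\[
 N(B)=\sum_{n\in\ZZ^2}\EE\sum_{\zeta\in Z_\omega\cap\Lambda_1(n)}
 \int_{\Lambda_1}|\tilde\Psi_\zeta|^2
 =\sum_{n\in\ZZ^2}\EE\sum_{\zeta\in Z_\omega\cap\Lambda_1}
 \int_{\Lambda_1(-n)}|\tilde\Psi_\zeta|^2=\rho .\qedhere
\]
\end{proof}

\begin{remark}
We close with two limitations of the result. The first is the density bound, which is
optimal for our construction. Suppose that $D^-(Z)>B/(4\pi)$, and that $W\in\cM$ satisfies
the first order condition $\Pi W\varphi_j=0$ for all $j\in Z/2$. Then $\Op(W)k_j=0$ by
\eqref{eq:Op}. The $k_j$ are complete in $\cF$ by Lemma~\ref{lem:SW}, so $W=0$. We do not
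know whether some other mechanism allows a non-constant bounded ergodic potential to
produce a jump larger than $B/(4\pi)$ at the bottom of the spectrum.

The second is that $V_{Z,\lambda}$ is finely tuned and depends on $Z$ non-locally. Our
examples thus leave open whether the IDS is continuous for all non-constant bounded
stationary potentials with a finite range of dependence. They do show that mixing,
analyticity and weak coupling together are not enough.
\end{remark}

\end{document}
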